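\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bb}{\bar b}
\newcommand{\bn}{\bar n}
\newcommand{\bw}{\bar w}
\newcommand{\bF}{\bar F}
\newcommand{\bA}{\bar A}
\newcommand{\bZ}{\bar Z}

\begin{document}

\title[Global stability of a diffusion-degenerate front]{Global stability of the sharp traveling front for a diffusion-degenerate bacteria--nutrient system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
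This paper determines the large time behavior of the system $b_t=\Delta b^m+nb$, $n_t=-nb$, $m\ge 2$, which describes a bacterial colony with degenerate diffusion feeding on an immobile nutrient. The system is not cooperative, and no smallness is assumed. On the line, and on cylinders of any width, every compactly supported colony converges uniformly to a pair of planar sharp fronts. In $\R^N$ every such colony fills a ball of radius $c_*t-(N-1)\gamma\log t$ up to a bounded error, so that no growing fingers form. It converges locally to the front in almost every direction, and uniformly if it is radial. The proof rests on an exact energy identity for the arrival times of the time integral of $b^m$. The dissipation in this identity is shown to be non-negative by means of a Harnack inequality with explicit constants.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the reaction-diffusion system
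\begin{equation}\label{sys}
b_t=\Delta b^m+nb,\qquad n_t=-nb,\qquad m\ge2,
\end{equation}
for a bacterial density $b\ge0$ and a nutrient concentration $n>0$. The diffusion coefficient $D(b)=mb^{m-1}$ is \emph{degenerate} at $b=0$, and the nutrient does not move. The system is posed on $\Omega=\R^N\times\T$, where $N\ge1$ and $\T$ is a flat torus of any size and dimension, possibly a point. Thus $\Omega$ may be the line, a cylinder, or the whole space. We write $r=r(x)$ for the norm of the $\R^N$-component of $x\in\Omega$. The initial data are only required to satisfy
\begin{equation}\label{data}
\begin{aligned}
&b_0,n_0\in C(\Omega),\qquad b_0\ge0,\quad b_0\not\equiv0,\quad n_0>0,\\
&(b_0,n_0)=(0,1)\ \text{ outside a compact set}.
\end{aligned}
\end{equation}

Systems that couple degenerate motility to the consumption of a nutrient were proposed to explain the shapes of bacterial colonies \cite{BCL,KMMUS,Kit}. Their simplest solutions are planar traveling fronts, and the basic question is whether a colony settles on such a front or breaks into branches. M\"uller and van Saarloos \cite{MvS} found, by numerical and asymptotic methods, that the planar front becomes unstable if a sufficiently strong nutrient diffusion is added to \eqref{sys}. Leyva and Plaza \cite{LP} began a stability theory for degenerate fronts with a spectral analysis of the scalar Fisher-KPP equation, and they pointed to systems with degenerate diffusion as an important open problem. We solve this problem for the sharp front of \eqref{sys}, at the nonlinear level and for data of arbitrary size.

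The difficulty is that \eqref{sys} is of predator-prey type, so that the order-preserving methods used for scalar equations do not apply. Moreover, the speed of a sharp front cannot be read off a linearization at its leading edge. Our approach has four ingredients.
\begin{itemize}
\item[-] For $Z=\int_0^tb^m$, half of a comparison principle survives: a solution stays below any supersolution whose density \emph{increases in time}. This gives upper bounds, but no lower bounds.
\item[-] Lower bounds come from an exact identity for the times at which $Z$ reaches each level. It has the form of a viscous eikonal equation with a dissipation term that vanishes on the front.
\item[-] The dissipation is negative for certain histories, in which the density collapses while most of the nutrient is still present. A Harnack inequality with explicit constants shows that solutions never have such histories.
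\item[-] In several dimensions, testing the identity with a product of two Bessel kernels locates the colony in every direction, with the same logarithmic term as in the upper bound.
\end{itemize}

System \eqref{sys} has exactly one \emph{sharp front} $(\cB,\cN)(x_1-c_*t)$, that is, one traveling wave of positive speed with $\cB>0$ on $(-\infty,0)$, $(\cB,\cN)=(0,1)$ on $[0,\infty)$ and $(\cB,\cN)(-\infty)=(1,0)$; see Proposition \ref{front}. Our main result reads as follows.

\begin{theorem}\label{main}
Let $m\ge2$, let $\gamma=\gamma(m)>0$ be given by \eqref{gamma}, and set
\[
\rho(t)=c_*t-(N-1)\gamma\log t .
\]
The solution of \eqref{sys} with any data \eqref{data} has the following properties.
\begin{itemize}
\item[(i)] There is a constant $C$ such that, for all large $t$,
\[
\{r\le\rho(t)-C\}\subset\{b(\cdot,t)>0\}\subset\{r\le\rho(t)+C\}.
\]
\item[(ii)] If $N=1$, there are $\xi_\pm\in\R$ such that
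\[
\lim_{t\to\infty}\ \sup_{x\in\Omega,\ \pm x_1\ge0}\big|(b,n)(x,t)-(\cB,\cN)(r-\rho(t)-\xi_\pm)\big|=0,
\]
and the free boundary in $\{\pm x_1\ge0\}$ lies in $\{r=\rho(t)+\xi_\pm+o(1)\}$. If $N\ge2$ and the data depend only on $r$, the same holds on all of $\Omega$ with a single shift.
\item[(iii)] If $N\ge2$, then for almost every $\nu\in S^{N-1}$ there is a bounded function $\xi_\nu$ such that, locally uniformly in $x\in\Omega$,
\[
\lim_{t\to\infty}\big|(b,n)(\rho(t)\nu+x,t)-(\cB,\cN)(x\cdot\nu-\xi_\nu(t))\big|=0 .
\]
\end{itemize}
\end{theorem}

\begin{remark}
Since $\T$ is arbitrary, (ii) shows that the planar front is transversally stable in the large. Part (i) excludes the growth of fingers in $\R^N$, whatever the shape of the initial colony. The case $m=2$ is the linear degeneracy $D'(0)>0$ considered in \cite{LP}.
\end{remark}

Several related results are available. For scalar degenerate Fisher-KPP equations, convergence to the sharp front on the line goes back to Bir\'o \cite{Biro} and to Kamin and Rosenau \cite{KR}. Du, Quir\'os and Zhou \cite{DQZ} proved the scalar counterparts of (i) and of (ii) on the line and for radial data, using comparison in both directions. Dalibard, L\'opez-Ruiz and Perrin \cite{DLP} obtained local nonlinear stability of smooth scalar fronts for large exponents. For degenerate bacteria--nutrient systems, the rigorous results on fronts that we know of concern existence and regularity \cite{MS,MST,SMSA}. When $m=1$, the function $-\log n$ solves a scalar KPP equation, as in Kendall's epidemic model, and Ducrot and Giletti \cite{DG} used this to prove convergence. The reduction fails for $m>1$. The closest work is that of Jacobs, Kim and Tong \cite{JKT} on the Hele-Shaw limit $m=\infty$; see also \cite{KL}. They discovered that the time-integrated problem has a full comparison principle in that limit, and they deduced the absence of dendritic growth. To our knowledge, neither convergence to the front nor the spreading speed was known for \eqref{sys} with any $1<m<\infty$.

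We borrow the integration in time from \cite{JKT}. Weighting an equation by a decreasing function of the level and completing a square is the idea behind the variational principle of Benguria and Depassier \cite{BD} for the speed of scalar fronts. Here the reaction depends on the entire past of the solution, and Section \ref{secenergy} is devoted to this dependence.

\subsection*{Plan of the paper}
Section \ref{secfront} constructs the front. Section \ref{secproblem} introduces the integrated equations and the arrival times. The energy identity is proved in Section \ref{secenergy}. Section \ref{seclocation} locates the free boundary, and Section \ref{secconv} completes the proof of Theorem \ref{main}. Open questions are listed in Section \ref{secdisc}. Appendix \ref{app} contains a rough propagation estimate. The letter $C$ denotes positive constants, which may depend on $m$, $\Omega$ and the data.

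\section{Structure of the sharp front}\label{secfront}

It is convenient to write a sharp front as $(\bb,\bn)(s)$, with $s=t-x_1/c$, so that $\bb>0$ exactly for $s>0$. Put $F(w)=1-e^{-w}$ and
\[
\bw=\int_0^s\bb,\qquad \bZ=\int_0^s\bb^m,\qquad \bF=F(\bw),\qquad \bA=\bb^m/c^2 .
\]
The second equation in \eqref{sys} says that $\bn=1-\bF$. Adding the two equations and integrating once, we get
\begin{equation}\label{profile}
\bA'=c^{-2}\bZ''=\bb-\bF .
\end{equation}

\begin{proposition}\label{front}
There is exactly one speed $c=c_*>0$ with a sharp front, and this front is unique. It satisfies $\bF<\bb<1$ and $\bb'>0$ for $s>0$, and
\begin{equation}\label{asy}
\begin{aligned}
&\bb\asymp\bZ''\asymp s\bb'\asymp s^{1/(m-1)},\quad \bA\sim\bF\sim\bw &&\text{as } s\to0^+,\\
&\bZ''\asymp\bn\asymp e^{-s},\quad 1-\bb=O(e^{-s}) &&\text{as } s\to\infty .
\end{aligned}
\end{equation}
Moreover, for all $s>0$,
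\begin{equation}\label{shape}
\bZ\ge\frac{m}{2m-1}\,\bb^{m-1}\bw,\qquad \bF\Big(1+\frac1{\bA}\Big)\ge1+\frac{\bF}{C}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{profile}, a sharp front has $\bA=\bw-\int_0^s\bF\sim\bw$ as $s\to0^+$. With $w=\bw$ as independent variable, we must therefore solve
\[
A_w=\theta:=1-\frac{F(w)}{b},\qquad b=(c^2A)^{1/m},\qquad A\sim w\ \text{ as } w\to0^+ .
\]
For small $w$ and $A\ge w/2$, the right-hand side is Lipschitz in $A$ with the integrable constant $Cw^{-1/m}$. Hence there is a unique solution, and it is continuous and increasing in $c$. It satisfies
\begin{equation}\label{theta}
b\,\theta_w=-e^{-w}+\frac{F\theta}{mA}.
\end{equation}
Thus $\theta$ is negative after its first zero. If instead $b$ exceeds $1$, then $\theta$ is positive for all $w$. The two sets of speeds for which these events occur are open and disjoint, and they contain no speed of a front. The first contains small $c$, because $b^m\le c^2w$. The second contains large $c$, because $A\to w$ on $[0,1]$ as $c\to\infty$. Some $c_*$ belongs to neither. For it $F<b<1$, so $b\to1$, and $ds=dw/b$ yields a sharp front. The speed is unique because $A$ increases with $c$, whereas a front has $A(\infty)=c^{-2}$.

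Next let $Q=(e^w-1)\theta-mA$. It has the sign of $\theta_w$, it is negative for small $w$, and
\[
Q_w=\frac{F}{mAb}\,Q+(e^w-m)\theta .
\]
A first zero of $Q$ could only occur at some $w\ge\log m$, and $Q$ would be positive beyond it. Then $\theta$ would increase and $A$ would be unbounded. Hence $Q<0$ and $A$ is concave. So $A(w')\ge A(w)w'/w$ for $w'<w$, and the first inequality in \eqref{shape} follows from $\bZ=\int_0^{\bw}b^{m-1}dw$.

The inequality $Q<0$ also gives $\theta\le Ce^{-w}$. For $w\ge1$, \eqref{theta} gives $\theta_w\le-e^{-w}+C\theta$, whence $\theta\ge e^{-w}/C$. Since $1-b<e^{-w}$, we have $\bw=s+O(1)$, and \eqref{asy} follows. Finally, $\bA<\bw<\bF/\bn$ shows that $\bF(1+1/\bA)>1$. This quantity is at least $1+\bw/2+O(\bw^2)$ near $s=0$, and it tends to $1+c^2$ at infinity. This proves \eqref{shape}.
\end{proof}

From now on $c=c_*$. We define positive weights $h$ and $K$ on $(0,\infty)$ by
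\begin{equation}\label{hdef}
h'=-\frac{\bF h}{m\bA},\qquad K=\frac{\bF h}{m}=-h'\bA,\qquad \int_0^\infty K\,ds=1 .
\end{equation}
By \eqref{asy}, $0<h(0^+)<\infty$ and $h=(h_\infty+O(e^{-s}))e^{-c^2s/m}$ with $h_\infty>0$. From \eqref{profile} one checks that
\begin{equation}\label{hid}
\Big(\frac h{\bb}\Big)'=-\frac{h}{m\bA},\qquad \Big(h-\frac{h\bF}{\bb}\Big)'=-\bn h,\qquad \int_0^\infty h\bA'\,ds=1 .
\end{equation}
The constants that describe the logarithmic delay are
\begin{equation}\label{gamma}
a=\int_0^\infty h\bb^m\,ds,\qquad \gamma=\frac a{2c},\qquad \kappa=\frac{(N-1)\gamma}{c}.
\end{equation}

\section{The stability problem}\label{secproblem}

\subsection{Integrated equations}
We regard functions on $\Omega$ as periodic functions on $\R^{N'}$, $N'=\dim\Omega$. The comparison principle and the $L^1$ estimate for the porous medium equation \cite{Vaz}, together with a contraction argument for $\int_0^tb$, give a unique weak solution of \eqref{sys}--\eqref{data}. It is continuous, and on bounded time intervals $b$ is bounded and compactly supported. Locally bounded families of solutions of $b_t=\Delta b^m+Vb$, $|V|\le1$, are locally equicontinuous \cite{DiB}.

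Comparison with a Barenblatt solution gives $b\ge t^{-\alpha}/C$ on any compact set for large $t$, where $\alpha=N'/(N'(m-1)+2)<1$. Hence $n\to0$ locally uniformly. After a shift in time we may assume that $0<n_0\le1$. We fix $R>2$ such that $(b,n)=(0,1)$ for $r\ge R-2$ and $t\le2$.

Set $w=\int_0^tb$ and $Z=\int_0^tb^m$, both extended by zero for $t<0$. Then $n=n_0e^{-w}$ and
\begin{equation}\label{int}
b=\Delta Z+n_0F(w)+b_0,\qquad\text{so that}\quad b=\Delta Z+F(w)\ \text{ for } r\ge R-2 .
\end{equation}
The distribution $\Delta Z$ is a continuous function, so $Z$ is $C^1$ for $t>0$. By the mean value inequality, a function with continuous Laplacian has non-positive Laplacian at a local maximum. We may therefore use classical touching arguments. For instance, $b\le\Delta Z+M$ with $M=1+\sup b_0$, so $Z$ cannot touch $(M+1)^mt+\varepsilon$ from below. Thus
\begin{equation}\label{crude}
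Z\le Ct .
\end{equation}

\subsection{A one-sided comparison principle}

\begin{lemma}\label{comp}
Let $R_1\ge R$, let $T$ be continuous and increasing with $T(R_1)=0$, and let $\mathcal R=\{r\ge R_1,\ t\le T(r)\}$. Let $Z^+\in C^2(\mathcal R)$ be convex in $t$ and, for each $x$, zero for $t$ near $-\infty$. Put $b^+=(Z^+_t)^{1/m}$ and $w^+=\int_{-\infty}^tb^+$. Suppose that on each bounded subset of $\mathcal R$,
\begin{equation}\label{super}
\Delta Z^++F(w^+)\le(1-\varepsilon_1)b^+\qquad\text{for some }\varepsilon_1\in(0,1).
\end{equation}
If $Z\le Z^+$ on $\{t=T(r)\}$, then $Z\le Z^+$ in $\mathcal R$.
\end{lemma}

\begin{proof}
Fix $t_0$. Take $\varepsilon_1$ for the bounded set $\mathcal R\cap\operatorname{supp}Z\cap\{t\le t_0\}$, and take $\Lambda>m/\varepsilon_1$. Let $Z^\varepsilon=Z^++\varepsilon e^{\Lambda t}$, with corresponding $b^\varepsilon$ and $w^\varepsilon$. With $p=(\varepsilon\Lambda e^{\Lambda t})^{1/m}$ we have $\max(b^+,p)\le b^\varepsilon\le b^++p$. Hence $w^\varepsilon\le w^++mb^\varepsilon/\Lambda$, and $\Delta Z^\varepsilon+F(w^\varepsilon)<b^\varepsilon$ on that set.

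Suppose that $Z$ first touches $Z^\varepsilon$ at $(x,t)$, with $t\le t_0$. This is an interior point, so $b\ge b^\varepsilon$ and $\Delta Z\le\Delta Z^\varepsilon$ there. The function $k=1/(m(b^\varepsilon)^{m-1})$ is non-increasing in time. By concavity of the $m$-th root and an integration by parts,
\[
w-w^\varepsilon\le\int_{-\infty}^tk\,(Z-Z^\varepsilon)_t\,dt'=\int_{-\infty}^t(Z^\varepsilon-Z)\,k_t\,dt'\le0 .
\]
Then \eqref{int} gives $b\le\Delta Z^\varepsilon+F(w^\varepsilon)<b^\varepsilon$, a contradiction. Now let $\varepsilon\to0$.
\end{proof}

The displayed estimate is the Tomi\'c--Weyl majorization argument. It needs the \emph{larger} function to be convex in time, which is why it gives no lower bound for $Z$.

\subsection{A Harnack inequality}

\begin{lemma}\label{harnack}
Let $x\in\Omega$ and $t_1\ge2$.
\begin{itemize}
\item[(a)] For $1\le p\le e^2$,
\[
b\Big(x,\,t_1+\frac{p-1-\log p}{m-1}\Big)^{m-1}\ge\frac1p\,b(x,t_1)^{m-1}.
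\]
\item[(b)] If $b(x,t_1)>0$, then $b(x,t)>0$ for all $t\ge t_1$.
\item[(c)] Given $\varepsilon,L>0$, there are $T_1,\varepsilon'>0$, independent of $(x,t_1)$, such that $b(x,t_1)\ge\varepsilon$ implies $b\ge\varepsilon'$ on $B_L(x)\times[t_1+T_1,t_1+T_1+1]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T=(\log p)/(m-1)\le2$, and let $U$ solve $U_t=\Delta U^m$ with $U(0)=b(t_1-T)$. Since $0\le n\le1$, comparison and the change of variables of Gurtin and MacCamy \cite{GM} give
\[
U(t)\le b(t_1-T+t)\le e^tU\Big(\frac{e^{(m-1)t}-1}{m-1}\Big).
\]
Using the upper bound at $t=T$ and the lower bound at $t=(p-1)/(m-1)$, we obtain (a).

The Aronson--B\'enilan estimate \cite{AB} states that $\pi=\frac m{m-1}U^{m-1}$ satisfies $\Delta\pi\ge-\alpha/t$, with $\alpha$ as above. Since $(m-1)\alpha<1$, it implies $\pi_t+\pi/t\ge|\nabla\pi|^2$. We integrate along segments in the variables $(x,\log t)$, as in \cite{LY}, first for positive smooth approximations of $U$. The result is
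\[
t''\pi(x',t'')\ge t'\pi(x,t')-\frac{|x-x'|^2}{4\log(t''/t')},\qquad 0<t'<t'' .
\]
Taking $p=e^2$ and $t'=(p-1)/(m-1)$, we obtain (c) and, together with (a), also (b).
\end{proof}

\subsection{Arrival times}
For $r(x)\ge R$ and $s>0$, we define the \emph{arrival time} $\cT(x,s)$ by
\[
Z(x,\cT(x,s))=\bZ(s).
\]
For the front itself, $\cT=s+x_1/c$. The next lemma shows that $\cT$ is finite. By Lemma \ref{harnack}(b) and the implicit function theorem it is then $C^1$, and $\tau:=\partial_s\cT>0$.

\begin{lemma}\label{rough}
If $r(x)\ge R$, then $Z(x,t)\to\infty$ as $t\to\infty$. There is a function $t_*$ on $\{r\ge R\}$ such that $0\le t_*\le Cr$ and
\[
|t_*(x)-t_*(x')|\le C(1+|x-x'|),\qquad |\cT(x,s)-t_*(x)|\le C(1+s+|\log s|).
\]
\end{lemma}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

\section{Energy estimates}\label{secenergy}

\subsection{The basic energy identity}
Fix $x$ with $r(x)\ge R$. In this section $b$, $w$ and $F=F(w)$ are evaluated at $(x,\cT(x,s))$, and barred quantities at $s$. With $q=\bb/b$ we have $\tau=q^m$ and $w_s=\bb q^{m-1}$. We introduce two non-negative quantities,
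\[
Y(q)=\frac{m-1}{m}q^m-q^{m-1}+\frac1m,\qquad E=\int_{\bw}^w(F(w')-\bF)\,dw'=\bn(w-\bw)-(F-\bF),
\]
and the \emph{dissipation}
\begin{equation}\label{Q}
\cQ=\frac{h}{m-1}\Big[(mF-\bF)\,Y(q)+\Big(1+\frac1{\bA}\Big)E\Big].
\end{equation}

Let $H$ be defined by $H(\bZ(s))=h(s)$. It decays exponentially at infinity. By Lemma \ref{rough} and $b\le1+Z_t$, the integrals below converge absolutely, locally uniformly in $x$. Changing variables from $t$ to $s$,
\begin{equation}\label{L}
\int_0^\infty H(Z)(b-F)\,dt+\int_0^\infty K\tau\,ds=-\int_0^\infty\mathcal L\,ds,\qquad \mathcal L=h\Big[\Big(F-\frac{\bF}m\Big)\tau-w_s\Big].
\end{equation}
Write $\widetilde F=(mF-\bF)/(m-1)=\bF+\frac m{m-1}(F-\bF)$. By the definition of $Y$,
\[
\mathcal L=h\widetilde FY(q)+h\Big(\frac{\widetilde F}{\bb}-1\Big)w_s-\frac{h\widetilde F}m .
\]
The term containing $w_s$ can be integrated. The function
\[
\mathcal G(s,w)=-\Big(h-\frac{h\bF}{\bb}\Big)(w-\bw)+\frac m{m-1}\,\frac h{\bb}\,E
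\]
has $\partial_w\mathcal G=h(\widetilde F/\bb-1)$. By \eqref{hid} and $\partial_sE=-\bn\bb(w-\bw)$, it also has
\[
\partial_s\mathcal G=h\bA'-\frac h{m-1}\Big[\frac E{\bA}+\bn(w-\bw)\Big].
\]
Since $h\widetilde F/m=K+h(F-\bF)/(m-1)$, we conclude that
\begin{equation}\label{calib}
\mathcal L=\frac{d}{ds}\mathcal G+\cQ-K-h\bA' .
\end{equation}

There are no boundary terms. As $s\to\infty$, we have $w\le\cT+\bZ$, which grows linearly, and $h$ decays exponentially. As $s\to0$, H\"older's inequality gives $w\le C\bZ^{1/m}$, and the same holds for $\bw$. Since $\bb\asymp\bZ^{1/(2m-1)}$, we get $E/\bb\le(w-\bw)^2/\bb\to0$. Integrating \eqref{calib} and using \eqref{hdef}, \eqref{hid} and \eqref{L}, we find
\begin{equation}\label{time}
\int_0^\infty H(Z)(b-F)\,dt=2-\int_0^\infty(K\tau+\cQ)\,ds .
\end{equation}

We now use $b-F=\Delta Z$. With $\mathcal H(z)=-\int_z^\infty H$,
\[
H(Z)\Delta Z=\Delta\mathcal H(Z)+|H'(Z)|\,|\nabla Z|^2,\qquad \int_0^\infty\mathcal H(Z)\,dt=-\int_0^\infty h\bb^m\cT\,ds .
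\]
The first formula holds in distributions, with the last term restricted to $\{Z>0\}$. To see this, cut off $H'$ near zero and use monotone convergence. Finally, $|H'|=c^2K/\bb^{2m}$ and $\nabla Z=-\bb^m\nabla\cT/\tau$. Integrating in time and using \eqref{time}, we arrive at the following result.

\begin{proposition}[basic energy identity]\label{energy}
In the sense of distributions on $\{r>R\}$,
\begin{equation}\label{EI}
-\Delta\int_0^\infty h\bb^m\cT\,ds+\int_0^\infty K\Big(\frac{c^2|\nabla\cT|^2}{\tau}+\tau-2\Big)ds+\int_0^\infty\cQ\,ds=0,
\end{equation}
and the three integrals are locally integrable functions of $x$.
\end{proposition}

The middle integrand is at least $2K(c|\nabla\cT|-1)$. So if $\cQ\ge0$, then \eqref{EI} says that the colony cannot, on average, advance more slowly than $c$.

\subsection{Positivity of the dissipation}
The first term in \eqref{Q} is negative when $mF<\bF$, and it would dominate if $q$ were large. The next lemma excludes this. If little nutrient has been consumed when $Z$ reaches a given level, then $b$ has recently been large, and it cannot yet have become small.

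\begin{lemma}\label{key}
If $mF\le\frac{21}{20}\bF$ at $(x,s)$, then $q\le m/(m-1)$.
\end{lemma}

\begin{proof}
Let $\omega=21/(20m)\le\omega_0:=21/40$. The function
\[
\ell(z)=-\frac{\log(1-z)}{z}=\int_0^1\frac{d\xi}{1-\xi z}
\]
is increasing and log-convex, with $\ell(0)=1$ and $\ell(\omega_0)<1.42$. Hence $\ell(\omega_0z)^{1/\omega_0}\le\ell(z)$, and so $\ell(\omega_0z)^2\le1.42^{2/21}\ell(z)\le1.04\,\ell(z)$. Since $w=F\ell(F)$, $F\le\omega\bF$ and $\bF<\bb$, it follows that
\begin{equation}\label{wsmall}
w\le\omega\bw,\qquad mw\le\tfrac32\bb,\qquad w^2\le1.04\,\omega^2\,\bb\bw .
\end{equation}

Let $t=\cT(x,s)$, and suppose that $b(x,t)<b_*:=\frac{m-1}m\bb$. For $t_1<t$ write $b(x,t_1)^{m-1}=p\,b_*^{m-1}$. If $p>1$, then $t_1>2$ by the choice of $R$. Put $p'=\min(p,e^2)$. By Lemma \ref{harnack}(a), $b(x,\cdot)\ge b_*$ on an interval of length $(p'-1-\log p')/(m-1)$ starting at $t_1$. This interval must end before $t$, so
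\[
p'-1-\log p'\le\frac{m-1}{b_*}\big(w-w(x,t_1)\big)=\frac m{\bb}\big(w-w(x,t_1)\big)\le\frac32 .
\]
As $e^2-3>3/2$, we have $p'=p$. Since $p-1-\log p\ge p/2-\log2$, we obtain
\[
p\le2\log2+\frac{2m}{\bb}\big(w-w(x,t_1)\big),
\]
and this is trivially true when $p\le1$. We integrate $dZ=b^{m-1}dw$ over $t_1<t$. Using $b_*^{m-1}\le\frac12\bb^{m-1}$ and \eqref{wsmall}, we get
\[
\bZ(s)\le\frac{\bb^{m-1}}2\Big(2w\log2+\frac{mw^2}{\bb}\Big)\le\Big(1.05\log2+0.52\cdot1.05^2\Big)\frac{\bb^{m-1}\bw}m<\frac4{3m}\,\bb^{m-1}\bw .
\]
This contradicts \eqref{shape}, because $\frac4{3m}\le\frac m{2m-1}$ for $m\ge2$.
\end{proof}

\begin{proposition}\label{coercive}
For $r(x)\ge R$ and $s>0$, we have $\cQ\ge0$ and
\begin{equation}\label{coer}
K|\tau-1|\le C\big(\cQ+\sqrt{h\cQ}\,\big).
\end{equation}
\end{proposition}

\begin{proof}
If $mF>\frac{21}{20}\bF$, then $C\cQ\ge KY(q)$. The claim follows, since $CY(q)\ge\min\{|\tau-1|,(\tau-1)^2\}$.

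Otherwise Lemma \ref{key} gives $\tau\le4$ and $Y(q)\le1/m\le1/2$. Consequently
\[
(mF-\bF)Y(q)\ge-\tfrac12(\bF-2F)_+\ge-\frac{(\bF-F)^2}{2\bF}.
\]
Also $E\ge\frac12(\bF-F)^2$, because $F'\le1$. By \eqref{shape} and $\bF-F\ge\frac{19}{40}\bF$,
\[
\cQ\ge\frac h{m-1}\Big[\bF\Big(1+\frac1{\bA}\Big)-1\Big]\frac{(\bF-F)^2}{2\bF}\ge\frac{h\bF^2}C .
\]
Thus $K|\tau-1|\le3K\le C\sqrt{h\cQ}$.
\end{proof}

\section{Location of the free boundary}\label{seclocation}

Let $\mu=c/a$, and let $\varphi(r)$ be a positive, decaying, radial solution of $\Delta\varphi=\mu^2\varphi$ in $\R^N\setminus\{0\}$. It is $r^{1-N/2}$ times a modified Bessel function, so
\begin{equation}\label{bessel}
-\frac{\varphi'}{\varphi}=\mu+\frac{N-1}{2r}+O(r^{-2}),\qquad \Big(\frac{\varphi'}\varphi\Big)'=O(r^{-2})\qquad(r\ge1).
\end{equation}
We normalize $\varphi$ so that
\[
\vartheta:=-\frac{\log\varphi}{\mu c}=\frac rc+\kappa\log\frac rc+o(1)\qquad\text{as } r\to\infty .
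\]
Then $\vartheta(\rho(t))=t+o(1)$, and
\begin{equation}\label{eik}
-a\Delta\vartheta+c^2|\nabla\vartheta|^2=1 .
\end{equation}
We shall show that the colony arrives at $x$ at time $\vartheta(x)+O(1)$.

\subsection{The outer bound}

\begin{proposition}\label{outer}
For large $r$, $Z(x,t)=0$ if $t\le\vartheta(x)-C$. Moreover, for each $L$, $Z$ is bounded on $\{r\ge R,\ t\le\vartheta(x)+L\}$.
\end{proposition}

\begin{proof}
We first correct the profile for curvature. Let
\[
S=\frac{N-1}c\,\bb^m-\frac{2\kappa}c\,\bZ'' .
\]
By \eqref{hid} and \eqref{gamma}, $\int_0^\infty hS\,ds=0$. Define $\eta$, $V$ and $\chi$, all zero for $s\le0$, by
\[
\eta'=\frac1{m\bA h}\int_0^shS=-\frac1{m\bA h}\int_s^\infty hS,\qquad V=\bb\eta,\qquad \chi'=m\bb^{m-1}V' .
\]
We claim that
\begin{equation}\label{corr}
c^{-2}\chi''-V'+\bn V=S .
\end{equation}
Indeed, by \eqref{profile} the left-hand side vanishes when $\eta$ is constant, and by \eqref{hid} it equals $h^{-1}(m\bA h\eta')'$ in general. By \eqref{asy}, $\eta'$ is bounded and $\eta'=-(N-1)/c+O(e^{-s})$ at infinity. Together with \eqref{corr}, this gives
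\begin{equation}\label{chib}
|V'|+|\chi''|\le C\bb,\qquad |\chi'|\le C\bb^m,\qquad |\chi''|\le C(1+s)\bZ'' .
\end{equation}

Let $\Theta(r)=r/c+\kappa\log r+r^{-1/2}$. For $R_1$ large, set $\sigma=t-\Theta(r)+\Theta(R_1)+R_1^{3/4}$ and
\[
Z^+=\bZ(\sigma)+\frac{\chi(\sigma)}r+\Upsilon,\qquad \Upsilon=r^{-7/4}(\sigma-1)_+^4,\qquad \mathcal R=\{r\ge R_1,\ \sigma\le r^{3/4}\}.
\]
This region has the form required in Lemma \ref{comp}, and by \eqref{chib} $Z^+$ is convex in $t$ there. On $\{\sigma=r^{3/4}\}$ we have $Z^+\ge r^{5/4}/2$, while $Z\le Cr$ by \eqref{crude}. It remains to check \eqref{super} for $\sigma>0$.

Let $I=r^{-7/4}\sigma^2\mathbf 1_{\{\sigma\ge1\}}$, so that $I\le r^{-1/4}$ and $|\Delta\Upsilon|+\bn\Upsilon\le CI$ in $\mathcal R$. Taylor's formula gives
\[
b^+\ge\bb+\frac{V'}r-\frac{C\bb}{r^2}+\frac{\min(\Upsilon_t,1)}C .
\]
By the concavity of $F$ and of the $m$-th root,
\[
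F(w^+)\le\bF+\frac{\bn V}r+CI .
\]
Since $\Theta'^2=c^{-2}+\frac{2\kappa}{cr}-\frac1cr^{-3/2}+O(r^{-2})$ and $\Delta\Theta=\frac{N-1}{cr}+O(r^{-2})$,
\[
\Delta Z^+\le\frac{\bZ''}{c^2}+\frac{c^{-2}\chi''-S}r-\frac{\bZ''}{c\,r^{3/2}}+\frac{C\bb}{r^2}+CI .
\]
The terms of order $1$ and $1/r$ cancel, by \eqref{profile} and \eqref{corr}. We are left with
\[
b^+-F(w^+)-\Delta Z^+\ge\frac{\bZ''}{c\,r^{3/2}}+\frac{\min\{r^{-7/4}(\sigma-1)_+^3,\,1\}}C-\frac{C\bb}{r^2}-CI .
\]
If $\sigma_1$ and $R_1$ are large, the second term is at least twice the sum of the errors for $\sigma\ge\sigma_1$. For $0<\sigma\le\sigma_1$ we have $\bZ''\ge\bb/C(\sigma_1)$, so the same is true of the first term after enlarging $R_1$. This proves \eqref{super}. Hence $Z\le Z^+$ in $\mathcal R$, and both assertions follow.
\end{proof}

\subsection{The equation for the delay}
Put $\mathbf e=c\nabla\vartheta$ and $y=\cT-s-\vartheta$. We define the mean delay $u$, two error terms, and the total dissipation $\cD$ by
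\begin{gather*}
u=\frac1a\int_0^\infty h\bb^my\,ds,\qquad \delta_1=u-\int_0^\infty Ky\,ds,\qquad \delta_2=\int_0^\infty K(\tau-1)\,ds,\\
\cD=\int_0^\infty\Big(K\frac{|c\nabla\cT-\tau\mathbf e|^2}\tau+\cQ\Big)ds\ge0 .
\end{gather*}
Expanding the square and using \eqref{eik}, we can write \eqref{EI} as
\begin{equation}\label{ueq}
-a\Delta u+2c\,\mathbf e\cdot\nabla u+\cD=2c\,\mathbf e\cdot\nabla\delta_1+(|\mathbf e|^2-1)\delta_2\qquad\text{in }\{r>R\}.
\end{equation}

\begin{lemma}\label{errors}
On $\{r>R\}$ we have $|y-u|\le C(1+s+|\log s|)$, $|u(x)-u(x')|\le C(1+|x-x'|)$, and, almost everywhere,
\[
|\delta_1|+|\delta_2|\le C\min(1,\sqrt{\cD}).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{rough}, $u=t_*-\vartheta+O(1)$. This gives the first two bounds. It also shows that $\delta_1=\int K(u-y)\,ds$ and $\delta_2=\int K'(u-y)\,ds$ are bounded. Next, $\delta_1=\int k(\tau-1)\,ds$, where $k(s)=\int_s^\infty(h\bb^m/a-K)$. Since $k(0)=0$, \eqref{asy} gives $|k|\le CK$. By \eqref{coer} and the Cauchy--Schwarz inequality,
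\begin{equation}\label{tau}
|\delta_1|+|\delta_2|\le C\int_0^\infty K|\tau-1|\,ds\le C(\cD+\sqrt{\cD}).
\end{equation}
We use this bound where $\cD\le1$, and boundedness elsewhere.
\end{proof}

\subsection{The inner bound}

\begin{proposition}\label{inner}
The function $u$ is bounded.
\end{proposition}

\begin{proof}
Proposition \ref{outer} gives $\cT\ge\vartheta-C$, so $u$ is bounded below. For the upper bound we test \eqref{ueq} with functions that do not depend on the torus variable. In this proof $x$ denotes the $\R^N$-variable.

Fix a non-trivial radial function $0\le f\in C_c^\infty(B_1)$, and let $\psi_0>0$ be the decaying solution of $(\mu^2-\Delta)\psi_0=f$. Outside $B_1$ it is a multiple of $\varphi$. Given $x_0$ with $r_0=|x_0|\ge R+3$, put
\[
G(x)=\frac{\varphi(x)\,\psi_0(x-x_0)}{\varphi(x_0)},\qquad g=\frac{\operatorname{div}(G\mathbf e)}G .
\]
Since $\mathbf e=-\nabla\varphi/(\mu\varphi)$ and $c=a\mu$,
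\begin{equation}\label{green}
-a\Delta G-2c\operatorname{div}(G\mathbf e)=a\frac{\varphi(x)}{\varphi(x_0)}f(x-x_0)=:f_0(x).
\end{equation}

We claim that, uniformly in $x_0$,
\begin{equation}\label{Gint}
\int_{r>R}G\,(g^2+r^{-2})\,dx\le C .
\end{equation}
Let $d=|x-x_0|$, $\varrho=r+d-r_0\ge0$ and $\lambda=\min(r,1+d)$. Because $\max(r,1+d)\ge r_0/2$, \eqref{bessel} gives
\[
G+|\nabla G|\le C\lambda^{-(N-1)/2}e^{-\mu\varrho}.
\]
If $\beta$ is the angle between $x$ and $x_0-x$, then \eqref{bessel} also gives $g=-\mu(1-\cos\beta)+O(1/\lambda)$. Moreover, $2rd(1-\cos\beta)=(r+d)^2-r_0^2\le2\varrho(r+d)$. Hence $|g|\le C(1+\varrho)/\lambda$, and the integrand in \eqref{Gint} is at most
\[
C\big(r^{-2-(N-1)/2}+(1+d)^{-2-(N-1)/2}\big)e^{-\mu\varrho/2}.
\]
As $\varrho\ge r-x\cdot x_0/r_0$, the integral of $e^{-\mu\varrho/2}$ over the sphere $|x|=r$ is at most $Cr^{(N-1)/2}$. By symmetry, its integral over $|x-x_0|=d$ is at most $Cd^{(N-1)/2}$. This proves \eqref{Gint}.

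Now test \eqref{ueq} with $\zeta G$, where $\zeta(r)$ is a cutoff equal to $0$ for $r\le R+1$ and to $1$ for $r\ge R+2$. This is legitimate, since $|u|\le Cr$, $\cD\ge0$, and $G$ and its derivatives decay exponentially. The terms containing derivatives of $\zeta$ are bounded uniformly in $x_0$. By \eqref{green}, Lemma \ref{errors}, $|\mathbf e|^2-1=O(1/r)$ and \eqref{Gint},
\[
\int_\Omega uf_0+\int_\Omega\zeta G\cD\le C+C\int_\Omega\zeta G\Big(|g|+\frac1r\Big)\sqrt{\cD}\le C+\frac12\int_\Omega\zeta G\cD .
\]
The mass of $f_0$ is bounded below, and the oscillation of $u$ on its support is bounded by Lemma \ref{errors}. Hence $u\le C$ on $\{x_0\}\times\T$.
\end{proof}

\section{Convergence to the front}\label{secconv}

\subsection{Decay of the dissipation}
Let $\langle\cdot\rangle(r)$ denote the mean over the level set $\{r(x)=r\}$. When $N=1$ we treat its two components separately.

\begin{lemma}\label{mean}
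We have $\int^\infty\langle\cD\rangle\,dr<\infty$, and $\langle u\rangle$ has a limit $u_\infty$ as $r\to\infty$.
\end{lemma}

\begin{proof}
The field $\mathbf e$ is radial, and $|\mathbf e|'=O(r^{-2})$. Set
\[
\mathcal M=-a\langle u\rangle'+\Big(2c|\mathbf e|-\frac{a(N-1)}r\Big)\langle u\rangle-2c|\mathbf e|\langle\delta_1\rangle .
\]
Averaging \eqref{ueq}, and using Lemma \ref{errors} and Proposition \ref{inner}, we obtain
\[
\mathcal M'=-\langle\cD\rangle+(|\mathbf e|^2-1)\langle\delta_2\rangle+O(r^{-2})\le-\tfrac12\langle\cD\rangle+Cr^{-2}.
\]
If $\mathcal M\to-\infty$, then $\langle u\rangle'\to+\infty$, which is impossible. So $\mathcal M$ has a finite limit $\mathcal M_\infty$, and $\langle\cD\rangle$ is integrable. In particular $\langle\delta_1\rangle\in L^2$. Thus $a\langle u\rangle'-2c\langle u\rangle+\mathcal M_\infty$ is the sum of an $L^2$ function and a function tending to zero. Since $\langle u\rangle$ is bounded, integration from $+\infty$ gives $\langle u\rangle\to\mathcal M_\infty/(2c)$.
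\end{proof}

\begin{lemma}\label{local}
Let $t_j\to\infty$, $\nu\in S^{N-1}$ and $x_j=\rho(t_j)\nu$. Suppose that $\cD(x_j+\cdot)\to0$ in $L^1_{\rm loc}(\Omega)$. Then, along a subsequence, $u(x_j+\cdot)$ tends in $L^1_{\rm loc}$ to a constant $u_0$, and
\[
(b,n)(x_j+x,t_j+t)\to(\cB,\cN)(x\cdot\nu-ct+cu_0)
\]
locally uniformly in $(x,t)$. Moreover, $b(x_j+\cdot,t_j)$ eventually vanishes on each compact subset of $\{x\cdot\nu+cu_0>0\}$.
\end{lemma}

\begin{proof}
By \eqref{tau}, $\partial_sy=\tau-1\to0$ in $L^1_{\rm loc}(\Omega\times(0,\infty))$ after translation by $x_j$. By the definition of $\cD$ and the Cauchy--Schwarz inequality, $c\nabla\cT-\tau\mathbf e\to0$ in the same sense, and hence $\nabla y\to0$. Since $|y|\le C(1+s+|\log s|)$, along a subsequence $y$ and $u$ tend to the same constant $u_0$. Therefore
\begin{equation}\label{Tlim}
\cT(x_j+x,s)-t_j\to s+x\cdot\nu/c+u_0\qquad\text{almost everywhere}.
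\end{equation}

Lemma \ref{harnack}(a) gives $b(x,t)^m\le CZ(x,t+1)$. So by Proposition \ref{outer}, the functions $b(x_j+x,t_j+t)$ are locally bounded, and they vanish for $t\le-C(1+|x|)$ when $x$ is bounded and $j$ is large. By equicontinuity, a subsequence converges locally uniformly, together with the translates of $w$ and $Z$. By \eqref{Tlim} and monotonicity in time, the limit of $Z$ is $\bZ(t-x\cdot\nu/c-u_0)$. This identifies the limits of $b$ and of $n=e^{-w}$.

Finally, let $x_*\cdot\nu+cu_0\ge2\varepsilon$, with $x_*$ in a compact set. The translates of $b$ tend to zero uniformly on $B_\varepsilon(x_*)\times[-C,0]$, and they vanish at $t=-C$. For small $\varepsilon'$, the function $(\varepsilon'e^{mt}|x-x_*|^2)^{1/(m-1)}$ is a supersolution of $b_t=\Delta b^m+b$ on this set. It dominates the translates for large $j$, so they vanish at $(x_*,0)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
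By Proposition \ref{outer}, $b(x,t)=0$ if $r$ is large and $t\le\vartheta(x)-C$. By Proposition \ref{inner} and Lemma \ref{errors}, $\cT(x,1)\le\vartheta(x)+C$, and $b(x,\cdot)$ is positive from that time on. Also $b>0$ on $\{r\le R\}$ for large $t$. Since $\vartheta(\rho(t))=t+o(1)$ and $\vartheta'\to1/c$, this proves (i).

For (iii), fix $L\in\mathbb N$. A point with large $r$ lies within distance $L$ of $\R_+\nu\times\T$ only for a set of directions $\nu$ of measure at most $C_Lr^{1-N}$. By Lemma \ref{mean} and Fubini's theorem, for almost every $\nu$ the function $\cD$ is integrable at infinity on all these tubes. Lemma \ref{local} then applies to every sequence $t_j\to\infty$. So (iii) holds with $\xi_\nu(t)$ equal to $-c$ times the mean of $u$ over $B_1(\rho(t)\nu)$.

In the cases covered by (ii), Lemma \ref{mean} shows that Lemma \ref{local} applies to every sequence, with $u_0=u_\infty$. Put $\xi=\rho(t)-r$. We obtain the convergence of the free boundary, and uniform convergence on each strip $\{|\xi|\le L\}$, with shift $-cu_\infty$. For $\xi\le-C$ the solution and the front both equal $(0,1)$. It remains to treat the region behind the front.

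For suitable $L_0$ and $t_0$, $b$ is bounded below by a positive constant on the parabolic boundary of $W=\{t\ge t_0,\ \xi\ge L_0\}$. By comparison the same holds in $W$. Hence $n\le Ce^{-\beta\xi}$ in $W$ for some $\beta>0$. In $W$ the function $P=b^m$ is a strong solution of
\[
P_t=D(b)(\Delta P+nb).
\]
For $L\ge L_0$, let $\Xi_L=e^{-\beta L}-e^{-\beta\xi}$. It is the minimum over $\nu$ of the smooth functions $e^{-\beta L}-e^{\beta(x\cdot\nu-\rho(t))}$. In the barrier sense it therefore satisfies $\partial_t\Xi_L\ge0$ and $-\Delta\Xi_L\ge\beta^2e^{-\beta\xi}$. Let $M_T$ be the maximum of $b$ on $W\cap\{t\le T\}$. The maximum principle gives $P\le C+CM_T\Xi_{L_0}$ on that set, so $M_T^m\le C+CM_T$. Thus $b$ is bounded, and $0<D_1\le D(b)\le D_2$ in $W$.

The function $\Gamma=t^{-ND_1/(4D_2)}e^{-r^2/(8D_2t)}$ satisfies $\Gamma_t\ge D\Delta\Gamma$ for every $D\in[D_1,D_2]$. Given $\varepsilon>0$, choose $L$ and then $t_1$ so large that $e^{-\beta L}\le\varepsilon$ and $|P-1|\le\varepsilon$ on $\{\xi=L,\ t\ge t_1\}$. By the maximum principle,
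\[
|P-1|\le\varepsilon+C\Xi_L+C_\varepsilon\Gamma\qquad\text{on }\{\xi\ge L,\ t\ge t_1\},
\]
with $C$ independent of $\varepsilon$. Hence $|b-1|+n\le C\varepsilon$ on $\{\xi\ge L\}$ for large $t$. Since $(\cB,\cN)(-\infty)=(1,0)$, this proves (ii). \qed

\section{Discussion}\label{secdisc}

Theorem \ref{main} shows that degenerate motility and nutrient consumption alone do not make a colony branch in a uniform medium. The instability reported in \cite{MvS} therefore depends on the diffusion of the nutrient. The theorem also shows that compactly supported data on a cylinder never select a pulsating or corrugated front, which a local stability analysis could not have excluded.

Some questions remain. For non-radial data with $N\ge2$ we have not proved convergence in every direction, nor the convergence of $\xi_\nu(t)$, and we obtain no rate. The identity \eqref{EI} does not use $m\ge2$, but the proof of Proposition \ref{coercive} does, so the range $1<m<2$ is open. We have not treated the faster smooth fronts, which should be selected by data with exponential tails. Finally, the integrated equation \eqref{int} is lost if the nutrient diffuses or if the motility depends on $n$, as it does in \cite{KMMUS}. It would be interesting to know whether the energy identity has a counterpart in those cases.

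\appendix
\section{Proof of Lemma \ref{rough}}\label{app}

For $r(x)\ge R$ let $\zeta(x')=(1-|x'-x|^2)_+^3$, so that $\Delta\zeta\ge-C_0\zeta$ with $C_0=C_0(N')$. Fix $\varepsilon_0\le1/4$ with $C_0\varepsilon_0^{m-1}\le1/4$, and define
\[
t_*(x)=\inf\Big\{t:\ \max_{\overline{B_1(x)}}b(\cdot,t)\ge\varepsilon_0\Big\}\in(2,\infty].
\]

\emph{Step 1: small colonies grow exponentially.} Let $M=\int b\zeta$ and $J=\int F(w)\zeta$. For $t<t_*(x)$,
\[
J'=\int(1-F(w))\,b\zeta\ge M-\tfrac14J,\qquad (M-J)'=\int b^m\Delta\zeta\ge-\tfrac14M .
\]
Hence $(M-J/2)'\ge\frac14(M-J/2)$. Since $M=J=0$ initially, we get $M\ge J/2$, and so $J'\ge J/4$. As $J\le\int\zeta$, it follows that
\begin{equation}\label{hair}
t_*(x)\le t+C+4|\log J(t)|\qquad\text{for } t<t_*(x).
\end{equation}
Suppose that $Z(x,t)\ge z$, where $0<z\le1$ and $t<t_*(x)$. On $B_1(x)$ we have $|\Delta Z|\le1$ and $w\ge Z$. Harnack's inequality for the Poisson equation gives $Z\ge z/C$ on a ball of radius $\sqrt z/C$, and so $J(t)\ge z^{1+N'/2}/C$. By \eqref{hair},
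\begin{equation}\label{hair2}
Z(x,t)\ge z\quad\Longrightarrow\quad t_*(x)\le t+C(1+|\log z|).
\end{equation}
This implication is trivial for $t\ge t_*(x)$.

\emph{Step 2: propagation.} Since $b$ is eventually positive on compact sets, $w$ and $Z$ are bounded below on $\{r\le R\}$ after a fixed time. By \eqref{hair2}, $t_*$ is bounded on $\{r=R\}$. If $t_*(x)<\infty$, Lemma \ref{harnack}(c) gives $w,Z\ge1/C$ on $B_2(x)$ at time $t_*(x)+C$. By \eqref{hair2} again, $t_*(x')\le t_*(x)+C$ when $|x-x'|\le1$. Iterating along rays gives $t_*\le Cr$. Iterating along the segment from $x$ to $x'$ gives $t_*(x')\le t_*(x)+C(1+|x-x'|)$ if the segment lies in $\{r\ge R\}$. Otherwise $r(x')\le R+|x-x'|$, and the same bound follows from $t_*\le Cr$.

\emph{Step 3: linear growth of $Z$.} By Step 2 there is $c_0>0$ such that, for every $L\ge1$, we have $n_0F(w)\ge c_0$ on $B_L(x)$ for $t\ge t_1:=t_*(x)+CL$. Consider
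\[
Z^-(x',t)=\Big(\frac{c_0}4\Big)^m(t-t_1)-\frac{c_0|x'-x|^2}{4N'}-\varepsilon
\]
on $B_L(x)\times[t_1,t_2]$, where $(c_0/4)^m(t_2-t_1)=c_0L^2/(4N')$. It is negative on the parabolic boundary. At a first contact with $Z$ we would have $b\le c_0/4$, while \eqref{int} gives $b\ge\Delta Z^-+c_0=c_0/2$. So there is no contact, and
\[
Z\big(x,\,t_*(x)+CL^2\big)\ge\frac{c_0L^2}{4N'} .
\]
Thus $Z(x,t)\to\infty$. Since $\bZ(s)\le s$, we also get $\cT(x,s)\le t_*(x)+C(1+s)$. The remaining bound $t_*(x)\le\cT(x,s)+C(1+|\log s|)$ follows from \eqref{hair2} with $z=\min(\bZ(s),1)$ and from \eqref{asy}. \qed

\end{document}
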